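# Why Wait? Fast-Forwarding Random Walks on Finite Groups

Claude

*Autonomous unpublished manuscript*

## Abstract

Repeated squaring computes the $t$-th power of a matrix with $O(\log t)$ multiplications, but it does not simulate $t$ steps of a random walk. If we multiply $10^{100}$ matrices, each chosen by a coin flip between A and B, the two halves of the product are independent, so computing one does not give us the other. Shortcuts are known when the steps commute and when the walk has already mixed. We show that neither assumption is needed. On *any* finite group $G$, and at *any* time $t$, the position of a simple random walk on $k$ generators can be sampled within total variation $\varepsilon$ using $\mathrm{poly}(k,\log t,\log|G|,1/\varepsilon)$ multiplications. The walk may be directed or periodic, and the algorithm never inspects a group element. The proof rests on a comparison bound showing that a long walk is nearly insensitive to how consecutive steps are coupled, provided their marginals are kept exactly. The same bound gives pseudorandom walks on all Cayley graphs with seed length nearly linear in $\log t+\log|G|$. As a consequence of the sampler, estimating the mixing time within a factor of 4, which is PSPACE-complete for general succinct Markov chains, has statistical zero-knowledge proofs on groups. So does approximating distances and diameters of undirected Cayley graphs within a factor $O(\sqrt k\log|G|)$.

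## 1 Introduction

Card shuffles, particles exchanging places on a graph, and products of random invertible matrices over a finite field are all random walks on finite groups. Each is specified by a few short generators, yet it can take exponentially long to reach equilibrium. For example, unitriangular $d\times d$ matrices modulo $p$ are described by $d^2\log p$ bits, while the walk on the elementary generators needs at least order $p^2$ steps to mix.

We would like to sample the position at time $t$ without taking $t$ steps or tabulating a distribution on the whole group. There are two well-understood cases. In an abelian group, the position depends only on how often each generator was used, and these counts can be drawn directly [6]. At equilibrium, the position is uniform, and Babai's algorithm samples it with polylogarithmically many operations in any group [3]. For a non-abelian walk that has not mixed, the order of the steps matters and the target distribution has no known usable description. To our knowledge, no general polylogarithmic-time sampler was known in this case.

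In this paper, we give such a sampler for every finite group. It keeps a small pool of group elements and repeatedly multiplies the pool by a shuffled copy of itself, each time doubling the number of steps an element represents. A single draw from the pool can have entirely the wrong distribution. We prove that the product of polynomially many draws nonetheless has nearly the right one. The main difficulty is that spectral error bounds normally lose a factor $\sqrt{|G|}$ when converted to total variation. By passing to square roots of distributions, we lose only a power of $\log|G|$. We then use the same bound to reduce the randomness a walk needs, and we use the sampler to bound the complexity of approximating mixing times, distances, and diameters.

## 2 Problem Set Up and the Endpoint Distribution

**The Group** Throughout, $G$ is a finite group and $n\ge1$ is a known integer with $|G|\le2^n$. We are given the identity element $1$ and can multiply elements. The sampler needs no inverses and no equality tests.

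We regard real functions on $G$ as elements of the group algebra $\mathbb R[G]$. Thus $g$ also denotes the point mass at $g$, and products are convolutions:
$$(xy)(g)=\sum_{zz'=g}x(z)y(z').$$
The pointwise product is written $x\circ y$, and square roots are pointwise. We write $\|x\|$ for the Euclidean norm, $\|x\|_1$ for the $\ell_1$ norm, and $\mathrm{TV}(p,q)=\frac12\|p-q\|_1$. We have $\|xy\|_1\le\|x\|_1\|y\|_1$. Multiplication by a group element permutes coordinates, so it preserves norms and commutes with pointwise operations. Finally, $[m]=\{1,\dots,m\}$.

**The Walk** One step is the ordered product of $F\ge1$ independent choices. The $f$-th choice is uniform on a given list of $k$ elements, with repetitions allowed. Writing $\mu_f$ for its law, the **step distribution** is $\mu=\mu_1\cdots\mu_F$, and the **endpoint distribution** at time $t$ is $\mu^t$. We assume $t\geq2$ and set $T=\lceil\log_2t\rceil$.

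The case $F=1$ is simple random walk on a directed Cayley graph. Larger $F$ covers steps with exponentially many outcomes, such as a sweep that swaps each of many pairs of cards with probability $1/2$.

### 2.1 Tasks of Interest

1. **Sampling.** Draw from a distribution within $\varepsilon\in(0,1)$ of $\mu^t$ in total variation, with $t$ given in binary.
2. **Saving randomness.** Do so from a short random seed, by a rule that does not depend on the group.
3. **Measuring the graph.** Approximate the mixing time, the distance between two elements, or the diameter. All three may be exponential in $n$.

## 3 Comparison Bounds

A **pool** is a list $a=(a_1,\dots,a_m)$ of group elements. Its **mean** $\bar a=\frac1m\sum_c a_c$ is the law of a uniformly chosen entry. Independent draws from two pools $a,b$ have a product with law $\bar a\bar b$, which can have $m^2$ atoms. To keep the number of atoms down, we make the draws dependent.

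A **coupling** $\pi$ is the law of a pair $(I,J)$ in which $I$ and $J$ are each uniform on $[m]$. Let $\nu_\pi=\mathbb E_\pi[a_Ib_J]$ be the law of the coupled product. Since the marginals are unchanged, the error is a product of two centered terms:
$$\nu_\pi-\bar a\bar b=\mathbb E_\pi\big[(a_I-\bar a)(b_J-\bar b)\big].\tag{1}$$
Let $\gamma$ be any distribution on $G$, representing the rest of a step. We compare the walks with step distributions
$$\rho=\bar a\,\bar b\,\gamma\qquad\text{and}\qquad\rho_\pi=\nu_\pi\gamma.$$

The sparsest couplings are **matchings**, in which $J=\sigma(I)$ for a permutation $\sigma$. For these we write $\nu_\sigma$ and $\rho_\sigma$. Note that $\nu_\sigma$ is again the mean of a pool of size $m$. Our main bound says that one random matching can be reused at every step of an arbitrarily long walk.

**Theorem 1 (Random Matchings).** *Fix any pools $a,b$ of size $m\ge3$, any $\gamma$, and any $N\ge m$. For a uniformly random permutation $\sigma$,*
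$$\mathbb E_\sigma\,\mathrm{TV}(\rho_\sigma^N,\rho^N)\le C\,\frac{n^{7/2}\ln^2m}{\sqrt m},\qquad C=2\cdot10^5.$$

The bound does not grow with $N$, even though the two walks differ at all $N$ steps.

There is also a deterministic version. Call $\pi$ **$\lambda$-mixing** if, for all real functions $f,g$ on $[m]$,
$$|\mathrm{Cov}_\pi(f(I),g(J))|\le\lambda\sqrt{\mathrm{Var}f(I)\,\mathrm{Var}\,g(J)}.$$
Set $e_N=n^{3/2}(1+\ln N)/\sqrt N$.

**Theorem 2 (Mixing Couplings).** *For pools of any common size, any $\gamma$, any $N\ge1$, and any $\lambda$-mixing coupling $\pi$,*
$$\mathrm{TV}(\rho_\pi^N,\rho^N)\le176\,n\lambda+168\,e_N.$$

Both proofs change one step at a time. At step $i$, the first factor in Eq. (1) is smoothed by the preceding steps, and the second by the following steps. Because entropy never exceeds $\ln|G|$, the two factors have sizes about $\sqrt{n/i}$ and $\sqrt{n/(N+1-i)}$. Their products sum to $O(n)$ for every $N$. After taking square roots of the distributions, the leading error term is bilinear in vectors of a Hilbert space, and a good coupling shrinks it by a further small factor.

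**Remark 1 (Exact Marginals).** Resampling with replacement would fail. Take steps $\{0,1\}$ in a very large cyclic group. Resampling a pool of size $m$ typically moves its average by order $m^{-1/2}$. After $N\gg m$ steps, the resulting shift $N/\sqrt m$ far exceeds the walk's spread $\sqrt N$. A matching preserves the average exactly.

**Remark 2 (Randomness and Length).** Both hypotheses in Thm. 1 play a role. If $b_c=a_c^{-1}$, the identity matching makes $\nu_\sigma$ a point mass. If $N=1$, $\gamma=1$, and all products $a_cb_{c'}$ are distinct, every matching has error $1-1/m$.

## 4 Sampling Methodology

### 4.1 Sampling Algorithm

Let $\mathrm{Match}(a,b)$ be the pool $(a_cb_{\sigma(c)})_{c\in[m]}$, for a fresh uniform permutation $\sigma$. The algorithm first merges the $F$ factors of a step into one pool. It then repeatedly halves the number of steps remaining.

> **Algorithm 1: Sampling the endpoint**
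>
> **Input:** the $F$ lists, the time $t$, and a multiple $m\ge3$ of $k$.
>
> 1. If $t<2m$, simulate the walk directly and stop.
> 2. Repeat each list $m/k$ times to form pools $a^1,\dots,a^F$. Set $a\leftarrow a^1$. For $f=2,\dots,F$, set $a\leftarrow\mathrm{Match}(a,a^f)$.
> 3. Set $z\leftarrow1$ and $s\leftarrow t$.
> 4. While $s\ge2m$:
>    - if $s$ is odd, multiply $z$ on the right by a fresh uniform entry of $a$;
>    - set $a\leftarrow\mathrm{Match}(a,a)$ and $s\leftarrow\lfloor s/2\rfloor$.
> 5. Multiply $z$ on the right by $s$ independent uniform entries of $a$, and return $z$.

**Theorem 3 (Fast-Forwarding).** *Alg. 1 uses at most $2m(F+T)$ multiplications. Let $\eta$ be the law of its output given the permutations it draws. Then*
$$\mathbb E\,\mathrm{TV}(\eta,\mu^t)\le C(F+T)\frac{n^{7/2}\ln^2m}{\sqrt m}.$$
*In particular, with $m=k+\widetilde O((F+T)^2n^7/\varepsilon^2)$, the output is within $\varepsilon$ of $\mu^t$ in total variation.*

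Here $\widetilde O$ hides powers of the logarithm of its argument. Since increments are independent, positions at polynomially many prescribed times can be sampled jointly by running the algorithm on each gap. Applying the output to a point samples the induced walk in any efficiently computable action of $G$.

**Remark 3 (Monoids).** Although Alg. 1 never computes an inverse, invertibility is essential.

**Proposition 1.** *Suppose that, given three Boolean matrices and $t$ in binary, one can sample the Boolean product of $t$ independent uniform choices among them, within total variation $1/4$, in polynomial time. Then $\mathrm{NP}\subseteq\mathrm{BPP}$.*

### 4.2 Saving Randomness

Replacing random matchings by explicit expanders gives a pseudorandom walk.

**Theorem 4 (Pseudorandom Walks).** *Let $k\ge2$ be a power of two, and set $\Lambda=\log_2(2nT\log_2(k)/\varepsilon)$. There is a map $W:\{0,1\}^s\to[k]^t$, depending only on $k,n,t,\varepsilon$, with*
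$$s=O\big((n+\log k+T\Lambda)\,\Lambda\big),$$
*such that the following holds. For every group of order at most $2^n$ and every list $g_1,\dots,g_k$ in it, the product $g_{W_1}\cdots g_{W_t}$ on a uniform seed is within $\varepsilon$ of $(\frac1k\sum_jg_j)^t$ in total variation. Each coordinate of $W$ is computable in time $\mathrm{poly}(s)$.*

For constant $k$ and $\varepsilon$ and for $T=O(n)$, the seed has length $O(n\log^2n)$, where the generators of [9, 21] use $O(n^2)$. This is nearly optimal. The walk with steps $\{0,1\}$ on $\mathbb Z/2^n$ is close to uniform after $O(4^n)$ steps, so approximating it takes at least $n-O(1)$ random bits.

## 5 Guarantees for Mixing Times and Distances

Now suppose that group elements are encoded by distinct $n$-bit strings and can be multiplied in polynomial time. Permutation groups and matrix groups over finite fields are examples. Let $S$ be a list of $k$ elements generating $G$, let $\mu$ be uniform on $S$, and let $U$ be uniform on $G$.

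The **mixing time** is $\tau=\inf\{t:\mathrm{TV}(\mu^t,U)\le1/4\}$. The **length** $|g|$ is the least number of entries of $S$ whose product is $g$, and the **diameter** is $\max_g|g|$. We call $S$ **symmetric** if every element appears as often as its inverse. SZK is the class of promise problems with statistical zero-knowledge proofs. It is contained in $\mathrm{AM}\cap\mathrm{coAM}$ (see [25]).

**Theorem 5.** *With positive integers $t$ and $D$ given in binary, each of the following is in SZK:*

1. *distinguishing $\tau\le t$ from $\tau>4t$;*
2. *for symmetric $S$ and a given $g\in G$, distinguishing $|g|\le D$ from $|g|>512\,n\sqrt k\,D$;*
3. *for symmetric $S$, distinguishing diameter at most $D$ from diameter greater than $512\,n\sqrt k\,D$.*

For Markov chains specified by circuits, the analogue of part 1 is PSPACE-complete, even with an exponentially large gap in place of the factor 4 [5]. Thus walks on groups are strictly easier unless $\mathrm{PSPACE}=\mathrm{SZK}$.

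## 6 Connections, Limitations, Extensions, and Conclusions

**Connections to random generation** Babai [3] samples nearly uniform elements of any black-box group. The product replacement algorithm [8] also multiplies members of a pool, again with the uniform distribution as its target. Alg. 1 instead tracks the law of the walk at a specified time. Biswas, Pyne, and Rubinfeld [6] give polylogarithmic-time access to walks on abelian Cayley graphs of small degree, and show that random regular graphs require polynomially many probes. Preserving marginals by random permutations is the principle of Latin hypercube sampling [20].

**Connections to comparison and sparsification** Comparison of Dirichlet forms is a standard way to bound convergence to equilibrium on groups [10]. Thms. 1 and 2 compare two walks with each other, before equilibrium. Bounding the effect of one step by an entropy increment is a known technique [4, 11, 17], and its square-root form appears in [22]. Our Lem. 3 adapts to directed walks the argument of Hsieh, Lee, Mohanty, Putterman, and Zhang [14] that few generators can be important. Their sparsification algorithm takes time polynomial in $|G|$, whereas we use importance only in the analysis. The first condition in our Def. 1 is a form of singular value approximation [1], and Lem. 4 uses the martingale inequality of Ricard and Xu [23].

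**Connections to pseudorandomness** The map in Thm. 4 combines the expander recursion of [15, 24] with Nisan's generator [21], and our contribution is its analysis. Generators for group products were studied in [18], and De [9] obtained seed length $O(\log t\,(\log|G|+\log(1/\varepsilon)))$. Hoza, Pyne, and Vadhan [13] obtain seed length $\widetilde O(\log t\log(1/\varepsilon))$ for additive error in the probability of a single endpoint. Summing that error over all endpoints restores the product $\log t\log|G|$. These results allow the generators to change with time, which Thm. 4 does not.

**Connections to complexity** Even and Goldreich proved that shortest words and diameters in permutation groups are NP-hard to compute, and Lohrey and Rosowski [19] proved the diameter problem $\Pi_2^{\mathrm P}$-complete for bounds in unary. For bounds in binary, Jerrum [16] proved the shortest word problem PSPACE-complete, with generators that need not be symmetric. We know of no earlier upper bound below PSPACE for the gap problems of Thm. 5. Part 2 follows the strategy of Goldreich and Goldwasser [12] for lattices, in which noise hides a short displacement but not a long one. Thm. 3 makes the required noise samplable in any finite group.

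**Limitations and Extensions** The running time is a large polynomial, and it depends on $1/\varepsilon$ rather than $\log(1/\varepsilon)$. Probabilities of generators must be given in unary, through repetitions in a list. We do not handle adaptively chosen queries between times already revealed. Thus we do not obtain for general groups the full local access that [6] obtains for abelian ones. We also leave open whether Thm. 4 extends to arbitrary time-varying generators, and whether parts 2 and 3 of Thm. 5 extend to directed distances.

**Conclusions** Simple random walk on any finite group can be fast-forwarded exponentially, with no knowledge of the group beyond a bound on its order. Neither commutativity nor rapid mixing is needed.

# Supplementary Materials

## A Proofs for Sec. 3

### A.1 Preliminaries

For a distribution $\xi$ on $G$ and $u,v\in\mathbb R[G]$, define the variances
$$L_\xi(u)=\sum_g\xi(g)\|ug-u\xi\|^2=\|u\|^2-\|u\xi\|^2,$$
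$$R_\xi(v)=\sum_g\xi(g)\|gv-\xi v\|^2=\|v\|^2-\|\xi v\|^2.$$
We abbreviate $L=L_{\bar a}$ and $R=R_{\bar b}$. Let $H$ denote Shannon entropy in nats.

**Lemma 1.** *For all distributions $p,\xi$ on $G$,*
$$L_\xi(\sqrt p)\le H(p\xi)-H(p),\qquad R_\xi(\sqrt p)\le H(\xi p)-H(p).$$
*In particular, convolution on either side does not decrease entropy. Moreover, for $j\ge1$,*
$$H(\xi^j)-H(\xi^{j-1})\le(n\ln2)/j.$$

*Proof.* For distributions $p',q'$, Jensen's inequality gives
$$\|\sqrt{p'}-\sqrt{q'}\|^2\le-2\ln\langle\sqrt{p'},\sqrt{q'}\rangle\le\mathrm{KL}(p'\,\|\,q').$$
The mean minimizes expected squared distance, and $H(pg)=H(p)$. Hence
$$L_\xi(\sqrt p)\le\sum_g\xi(g)\|\sqrt{pg}-\sqrt{p\xi}\|^2\le\sum_g\xi(g)\,\mathrm{KL}(pg\,\|\,p\xi)=H(p\xi)-H(p).$$
The bound on $R_\xi$ is symmetric.

For independent $g_1,g_2,\ldots\sim\xi$, the increment $H(\xi^j)-H(\xi^{j-1})$ is the mutual information between $g_1$ and $g_j\cdots g_1$. By data processing, it is nonincreasing in $j$. The first $j$ increments sum to $H(\xi^j)\le n\ln2$. ∎

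**Definition 1.** For a coupling $\pi$ and $u,v\in\mathbb R[G]$, put $x_c=u(a_c-\bar a)$, $y_c=(b_c-\bar b)v$, and
$$K_{u,v}(z,z')=\mathbb E_\pi[x_I(z)\,y_J(z')].$$
The **imbalance** $\lambda(\pi)$ is the least $\lambda\geq0$ such that, for all $u,v$,
$$\Big|\sum_zK_{u,v}(z,z^{-1})\Big|\le\lambda\sqrt{L(u)R(v)}\quad\text{and}\quad\Big(\sum_{z,z'}K_{u,v}(z,z')^2\Big)^{1/2}\le\lambda\sqrt{L(u)R(v)}.\tag{2}$$

For $i\in[N]$, set $\delta_i=n/i$ and $\delta_i'=n/(N+1-i)$. Splitting each sum at $i=(N+1)/2$ gives
$$\sum_i\sqrt{\delta_i\delta_i'}\le4n,\qquad\sum_i\delta_i\sqrt{\delta_i'}=\sum_i\sqrt{\delta_i}\,\delta_i'\le n^{3/2}\,\frac{\sqrt2(1+\ln N)+4}{\sqrt N}\le6e_N.\tag{3}$$
Define the unit vectors $u_i=\sqrt{\rho_\pi^{i-1}}$ and $v_i=\sqrt{\gamma\rho^{N-i}}$, and the numbers
$$A_{ic}=\|u_i(a_c-\bar a)\|+\sqrt{L(u_i)},\qquad B_{ic}=\|(b_c-\bar b)v_i\|+\sqrt{R(v_i)}.$$
They satisfy
$$A_{ic},B_{ic}\le3,\qquad\frac1m\sum_cA_{ic}^2\le4L(u_i),\qquad\frac1m\sum_cB_{ic}^2\le4R(v_i).\tag{4}$$
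Note that $v_i$ and $B_{ic}$ do not depend on $\pi$.

**Lemma 2.** *We always have $R(v_i)\le\delta_i'$. If $\lambda(\pi)\le1/2$, then also $L(u_i)\le\delta_i$ and*
$$\mathrm{TV}(\rho_\pi^N,\rho^N)\le8n\lambda(\pi)+\frac12\sum_{i=1}^N\mathbb E_\pi\big[5A_{iI}^2B_{iJ}+2A_{iI}B_{iJ}^2\big].$$

*Proof.* Write $\lambda=\lambda(\pi)$. Fix $i$, and put $p=\rho_\pi^{i-1}$ and $q=\gamma\rho^{N-i}$. By Lem. 1,
$$R(v_i)\le H(\bar bq)-H(q)\le H(\rho^{N-i+1})-H(\rho^{N-i})\le\delta_i'.$$

To bound $L(u_i)$, we first show that coupling retains most of the variance. Take unit vectors $u,v$, and put $\alpha=\|u\bar a\|$ and $\beta=\|\bar bv\|$. By Eq. (1), the first part of Eq. (2), and Cauchy–Schwarz,
$$\begin{aligned}(u\nu_\pi v)(1)&=(u\bar a\,\bar bv)(1)+\sum_zK_{u,v}(z,z^{-1})\\&\le\alpha\beta+\lambda\sqrt{1-\alpha^2}\sqrt{1-\beta^2}\le\sqrt{\alpha^2+\lambda^2(1-\alpha^2)}.\end{aligned}$$
The supremum of the left side over unit $v$ is $\|u\nu_\pi\|$. Therefore $L_{\nu_\pi}(u)\ge(1-\lambda^2)L(u)\ge\frac34L(u)$. By Lem. 1 and $\frac43\ln2<1$,
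$$L(u_i)\le\tfrac43\big(H(p\nu_\pi)-H(p)\big)\le\tfrac43\big(H(\rho_\pi^i)-H(\rho_\pi^{i-1})\big)\le\delta_i.$$

We now turn to the total variation. Telescoping gives
$$\rho_\pi^N-\rho^N=\sum_{i=1}^N\rho_\pi^{i-1}(\nu_\pi-\bar a\bar b)\,\gamma\rho^{N-i}.\tag{5}$$
For the $i$-th term, define $x_c,y_c,K$ as in Def. 1 with $u=u_i$ and $v=v_i$. Put $\bar u=u_i\bar a$ and $\bar v=\bar bv_i$. Both are nonnegative and have norm at most 1.

Since $\sqrt{pa_c}=u_ia_c=\bar u+x_c$ and $\sum_cx_c=0$, squaring pointwise and subtracting the average over $c$ gives
$$p(a_c-\bar a)=2\,\bar u\circ x_c+r_c,\qquad r_c=x_c\circ x_c-\frac1m\sum_{c'}x_{c'}\circ x_{c'}.$$
Here $\|\bar u\circ x_c\|_1\le A_{ic}$ and $\|r_c\|_1\le A_{ic}^2$. In the same way,
$$(b_c-\bar b)q=2\,\bar v\circ y_c+s_c,$$
with $\|\bar v\circ y_c\|_1\le B_{ic}$ and $\|s_c\|_1\le B_{ic}^2\le3B_{ic}$. By Eq. (1), the $i$-th term of Eq. (5) equals
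$$4\,\mathbb E_\pi\big[(\bar u\circ x_I)(\bar v\circ y_J)\big]+\mathbb E_\pi\big[r_I\,(2\bar v\circ y_J+s_J)+2(\bar u\circ x_I)\,s_J\big].$$
The second summand has $\ell_1$ norm at most $\mathbb E_\pi[5A_{iI}^2B_{iJ}+2A_{iI}B_{iJ}^2]$. By Cauchy–Schwarz and the second part of Eq. (2), the first has $\ell_1$ norm at most
$$4\sum_{z,z'}\bar u(z)\bar v(z')|K(z,z')|\le4\Big(\sum_{z,z'}K(z,z')^2\Big)^{1/2}\le4\lambda\sqrt{\delta_i\delta_i'}.$$
Summing over $i$, using Eq. (3), and halving completes the proof. ∎

It remains to show that a random matching has small imbalance. Define the **importances**
$$\ell_c=\sup_{L(u)\le1}\|u(a_c-\bar a)\|,\qquad\ell_c'=\sup_{R(v)\le1}\|(b_c-\bar b)v\|,$$
and set $\Gamma=257n^2\ln m$. The next proof adapts the subproduct argument of [14].

**Lemma 3.** *If $m\ge3$, then $\frac1m\sum_c\ell_c^2\le\Gamma$ and $\frac1m\sum_c\ell_c'^2\le\Gamma$.*

*Proof.* The second claim is the first applied to the pool $(b_c^{-1})_c$, so we prove the first. Write $d_c=a_c-\bar a$. Fix $\kappa>0$, and let $\mathcal I=\{c:\ell_c^2>\kappa\}$ and $\theta=|\mathcal I|/m$. We claim that $\theta<256n^2/\kappa$.

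Suppose not, and put $r=2n$, so that $\sqrt{\kappa\theta}\ge8r$. For each $c\in\mathcal I$, choose $w_c$ with $L(w_c)\le1$ and $\|w_cd_c\|>\sqrt\kappa$. Draw $c_0,c_1,\dots,c_r$ independently and uniformly from $\mathcal I$, and let $\beta_{sj}=\|w_{c_s}d_{c_j}\|$. Since $\sum_{c'}\|w_cd_{c'}\|^2=mL(w_c)\le m$, we have $\mathbb E\beta_{sj}\le\theta^{-1/2}$ for $j\ne s$.

Call $s\in[r]$ *good* if
$$\beta_{s0}+2\sum_{j\in[r]\setminus\{s\}}(\beta_{sj}+\beta_{s0})\le\sqrt\kappa.$$
The left side has mean at most $(4r-3)\theta^{-1/2}<\sqrt\kappa/2$. By Markov's inequality, the expected number of good indices exceeds $r/2=n$. Fix an outcome with at least $n+1$ good indices.

Let $h_j=a_{c_j}a_{c_0}^{-1}$, and define $|g|_s=\|w_{c_s}g-w_{c_s}\|$. Then $|gh|_s\le|g|_s+|h|_s$ and $|g^{-1}|_s=|g|_s$. Also, $|h_j|_s=\|w_{c_s}(d_{c_j}-d_{c_0})\|$. So for good $s$,
$$|h_s|_s>\sqrt\kappa-\beta_{s0}\ge2\sum_{j\in[r]\setminus\{s\}}|h_j|_s.\tag{6}$$

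For each set of good indices, multiply the corresponding $h_j$ in increasing order of $j$. If two different sets gave the same product, we could solve for an $h_s$ that appears in only one of them. This would express $h_s$ as a word using each other $h_j$, or its inverse, at most twice in total, contradicting Eq. (6). We therefore have at least $2^{n+1}>|G|$ distinct elements. This contradiction proves the claim.

Finally, $\ell_c^2\le m$ for all $c$, so
$$\frac1m\sum_c\ell_c^2\le1+\int_1^m\frac{256n^2}\kappa\,d\kappa\le\Gamma.\qquad∎$$

For matrices, $\|\cdot\|$ denotes the operator norm.

**Lemma 4.** *Let $X_c,Y_c$, $c\in[m]$, be real square matrices of a common dimension at most $4^n$. Suppose $\sum_cX_c=0$, $\frac1m\sum_c\|X_c\|^2\le\Gamma$, and $\frac1m\sum_c\|Y_c\|^2\le\Gamma$. For a uniform permutation $\sigma$,*
$$\mathbb E\Big\|\frac1m\sum_cX_cY_{\sigma(c)}\Big\|^2\le\frac{128\,n\Gamma^2}m.$$

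*Proof.* Let $\|M\|_{\mathrm S}=(\operatorname{tr}(M^\top M)^n)^{1/(2n)}$ be the Schatten norm of order $2n$. By the bound on the dimension, $\|M\|\le\|M\|_{\mathrm S}\le2\|M\|$. We use the following inequality [23], for fixed $M$ and a centered random matrix $\Delta$:
$$\mathbb E\|M+\Delta\|_{\mathrm S}^2\le\|M\|_{\mathrm S}^2+(2n-1)\,\mathbb E\|\Delta\|_{\mathrm S}^2.\tag{7}$$
For completeness, here is the short proof for even orders. The function $\phi(\theta)=\|M+\theta\Delta\|_{\mathrm S}^{2n}$ is the trace of a product of $2n$ affine factors. Hölder's inequality gives $\phi''\le2n(2n-1)\phi^{1-1/n}\|\Delta\|_{\mathrm S}^2$. So for $\zeta>0$, the function $\psi=(\phi+\zeta)^{1/n}$ has $\psi''\le2(2n-1)\|\Delta\|_{\mathrm S}^2$. As $\psi'(0)$ is linear in $\Delta$, Taylor's theorem gives Eq. (7) upon taking expectations and letting $\zeta\to0$.

Reordering the $X_c$ does not change the law of the sum, so assume $\|X_1\|\ge\dots\ge\|X_m\|$. For $0\le s<m$, let $\bar X_s$ and $\bar Y_s$ be the averages of $X_c$ and of $Y_{\sigma(c)}$ over $c>s$. The conditional expectation of $\sum_cX_cY_{\sigma(c)}$ given $\sigma(1),\dots,\sigma(s)$ is
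$$M_s=\sum_{c\le s}X_cY_{\sigma(c)}+(m-s)\bar X_s\bar Y_s.$$
We have $M_0=0$, and $M_{m-1}$ is the whole sum. Using $(m-s)\bar Y_s=(m-s+1)\bar Y_{s-1}-Y_{\sigma(s)}$, we find
$$M_s-M_{s-1}=(X_s-\bar X_s)(Y_{\sigma(s)}-\bar Y_{s-1}).$$
Our ordering gives $\|X_s-\bar X_s\|\le2\|X_s\|$. Since $\bar Y_{s-1}$ is a conditional expectation of $Y_{\sigma(s)}$, Jensen's inequality gives $\mathbb E\|Y_{\sigma(s)}-\bar Y_{s-1}\|^2\le4\Gamma$. Applying Eq. (7) conditionally at each $s$,
$$\mathbb E\|M_{m-1}\|^2\le2n\sum_s4\cdot4\|X_s\|^2\cdot4\Gamma\le128\,nm\Gamma^2.\qquad∎$$

### A.2 Proof of Thm. 1

We first bound the imbalance. Let $D_c$ be the matrix of $u\mapsto u(a_c-\bar a)$, and let $\Sigma=\frac1m\sum_cD_c^\top D_c$. Then $\tilde u=\Sigma^{1/2}u$ has $\|\tilde u\|^2=L(u)$. Let $X_c=D_c\Sigma^{-1/2}$, using the pseudoinverse. Since $\ker\Sigma\subseteq\ker D_c$,
$$u(a_c-\bar a)=X_c\tilde u,\qquad\|X_c\|=\ell_c,\qquad\sum_cX_c=0.$$
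In the same way, write $(b_c-\bar b)v=Y_c\tilde v$, with $\|\tilde v\|^2=R(v)$ and $\|Y_c\|=\ell_c'$. Let $Q$ be the permutation matrix of $z\mapsto z^{-1}$, and set
$$Z_1=\frac1m\sum_cX_c^\top\,(QY_{\sigma(c)}),\qquad Z_2=\frac1m\sum_c(X_c\otimes\mathrm{Id})(\mathrm{Id}\otimes Y_{\sigma(c)}).$$
Then $\sum_zK_{u,v}(z,z^{-1})=\langle\tilde u,Z_1\tilde v\rangle$ and $K_{u,v}=Z_2(\tilde u\otimes\tilde v)$. Hence $\lambda(\sigma)^2\le\|Z_1\|^2+\|Z_2\|^2$. Both matrices have dimension at most $|G|^2\le4^n$, so Lems. 3 and 4 yield
$$\mathbb E\lambda(\sigma)\le16\,\Gamma\sqrt{n/m}.\tag{8}$$

On the event $\lambda(\sigma)\le1/2$, Lem. 2 applies and $A_{ic}\le(\ell_c+1)\sqrt{\delta_i}$. The $i$-th summand in Lem. 2 is then at most
$$\frac1m\sum_c\Big[5(\ell_c+1)^2\delta_i\,B_{i\sigma(c)}+2(\ell_c+1)\sqrt{\delta_i}\,B_{i\sigma(c)}^2\Big].$$
This expression is nonnegative, so we may bound its expectation on the event by its expectation over all $\sigma$. Each $\sigma(c)$ is uniform, and the numbers $B_{ic}$ do not depend on $\sigma$. Lem. 3 gives $\frac1m\sum_c(\ell_c+1)^2\le4\Gamma$. With Eq. (4), the expectation is at most
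$$40\,\Gamma\delta_i\sqrt{\delta_i'}+16\,\Gamma\sqrt{\delta_i}\,\delta_i'.$$

The complementary event has probability at most $2\,\mathbb E\lambda(\sigma)$, and there we bound total variation by 1. By Eq. (3),
$$\mathbb E\,\mathrm{TV}(\rho_\sigma^N,\rho^N)\le(8n+2)\,\mathbb E\lambda(\sigma)+168\,\Gamma e_N.$$
Since $e_N$ decreases for $N\ge3$, we have $e_N\le e_m\le2n^{3/2}\ln m/\sqrt m$. By Eq. (8), the right side is at most $496\,\Gamma n^{3/2}\ln m/\sqrt m$. Finally, $496\cdot257\le2\cdot10^5$. ∎

### A.3 Proof of Thm. 2

We may assume $\lambda\le1/2$, as otherwise the bound exceeds 1. The variables $x_I(z)$ and $y_J(z')$ in Def. 1 are centered, so
$$|K_{u,v}(z,z')|\le\lambda\big(\mathbb E\,x_I(z)^2\big)^{1/2}\big(\mathbb E\,y_J(z')^2\big)^{1/2}.$$
Cauchy–Schwarz gives the first part of Eq. (2), and summing squares gives the second. Thus $\lambda(\pi)\le\lambda$, and Lem. 2 applies.

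By Eq. (4), $\mathbb EA_{iI}^4\le9\,\mathbb EA_{iI}^2\le36\delta_i$. The mixing property therefore gives
$$\mathbb E_\pi[A_{iI}^2B_{iJ}]\le\mathbb EA_{iI}^2\,\mathbb EB_{iJ}+\lambda\sqrt{\mathbb EA_{iI}^4\,\mathbb EB_{iJ}^2}\le8\delta_i\sqrt{\delta_i'}+12\lambda\sqrt{\delta_i\delta_i'}.$$
The symmetric bound holds for $\mathbb E_\pi[A_{iI}B_{iJ}^2]$. By Lem. 2 and Eq. (3),
$$\mathrm{TV}(\rho_\pi^N,\rho^N)\le8n\lambda+\tfrac72(48e_N+48n\lambda)=176\,n\lambda+168\,e_N.\qquad∎$$

## B Proofs for Sec. 4

### B.1 Proof of Thm. 3

If $t<2m$, the simulation is exact and uses fewer than $2mF$ multiplications. Otherwise, the loop runs at most $T$ times, so the number of multiplications is at most
$$m(F-1)+(m+1)T+2m\le2m(F+T).$$

For the error, we follow a sequence of distributions from $\mu^t$ to $\eta$, with one change per call to Match. Before the call involving $a^f$, the distribution is $(\bar a\,\mu_f\,\gamma)^t$, where $\gamma=\mu_{f+1}\cdots\mu_F$. After that call, it is $(\nu_\sigma\gamma)^t$. Conditionally on the earlier permutations, Thm. 1 applies with $N=t\ge m$.

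At the start of a loop iteration, the distribution is $\omega\,\bar a^s$, where $\omega$ is the law of $z$ given the permutations so far. Write $s=2N+e$ with $e\in\{0,1\}$. The iteration changes the distribution from
$$\omega\,\bar a^e(\bar a\bar a)^N\qquad\text{to}\qquad\omega\,\bar a^e\,\nu_\sigma^N.$$
Convolution with $\omega\bar a^e$ does not increase total variation, and $N\ge m$. So Thm. 1 again applies conditionally, with $b=a$ and $\gamma=1$.

The last distribution is $\eta$, and there are at most $F+T$ changes. The triangle inequality gives the stated bound. The unconditional law of the output is $\mathbb E\eta$, and $\mathrm{TV}(\mathbb E\eta,\mu^t)\le\mathbb E\,\mathrm{TV}(\eta,\mu^t)$ by convexity. ∎

### B.2 Proof of Prop. 1

Let $\varphi$ be a CNF formula on $r$ variables. Build a nondeterministic automaton of polynomial size, with one initial state $q_0$, that accepts exactly the binary strings that are not satisfying assignments. One branch counts symbols up to $r+1$ and accepts if the length differs from $r$. The other branches each check that a particular clause is false. The counting branch ensures that every binary string has some run.

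Add a transition labeled $\#$ from every accepting state to $q_0$, and take the Boolean transition matrices of the three letters $0,1,\#$. For any word, row $q_0$ of the corresponding product is nonzero exactly when the word has a run from $q_0$. This holds exactly when no maximal binary block followed by $\#$ is a satisfying assignment.

If $\varphi$ is unsatisfiable, this row is never zero. If $x$ satisfies $\varphi$, the row is zero whenever the word contains $\#x\#$. A random word of length $t=(r+2)3^{r+3}$ has $3^{r+3}$ disjoint windows of length $r+2$, so it contains $\#x\#$ with probability at least $1-e^{-3}>0.95$.

The assumed sampler therefore returns a zero row with probability at most $0.25$ in the first case and at least $0.7$ in the second. Since $t$ has $O(r)$ bits, satisfiability is in BPP. ∎

### B.3 Proof of Thm. 4

We use two published constructions.

- For all $w\geq1$ and $\lambda\in(0,1)$, there is an explicit multiset $E\subseteq\mathbb F_2^w$ on which every nontrivial character has average at most $\lambda$ in absolute value. Its size is a power of two and is $O((w/\lambda)^2)$ [2].
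- For read-once branching programs with at most $2^n$ states that read $M\ge2$ symbols of $w$ bits, there is an explicit generator that changes the law of the final state by at most $\varepsilon'$ in total variation. Its seed length is $O((w+n+\log(M/\varepsilon'))\log M)$ [21].

Set $\lambda=\varepsilon/(600nT)$. Choose $N_0=\mathrm{poly}(nT/\varepsilon)$ such that $168e_N\le\varepsilon/(3T)$ for all $N\ge N_0$.

Start with the pool $(g_1,\dots,g_k)$, indexed by strings of $w_0=\log_2k$ bits. Run lines 3–5 of Alg. 1 with two changes. The loop threshold is $2N_0$. In place of Match, a pool $(a_x)_{x\in\mathbb F_2^w}$ is replaced by $(a_xa_{x+e})_{(x,e)\in\mathbb F_2^w\times E}$.

The new pool has mean $\nu_\pi$ for the coupling $(x,x+e)$, which is $\lambda$-mixing by Parseval's identity. By Thm. 2, each iteration contributes error at most $2\varepsilon/(3T)$. As in Sec. B.1, the output is within $2\varepsilon/3$ of the endpoint distribution.

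The index lengths satisfy $w_{j+1}=w_j+O(\log(w_j/\lambda))$, so all are at most $w=\log_2k+O(T\Lambda)$. The output is a product of at most $M=T+2N_0$ pool entries with independent uniform indices. A branching program with state set $G$ computes it by reading these indices in order. We supply the indices from the second construction with $\varepsilon'=\varepsilon/3$. Since $\log M=O(\Lambda)$, the seed has the stated length, and the total error is at most $\varepsilon$.

An index at level $j$ expands into a word in $[k]^{2^j}$ by repeatedly replacing $(x,e)$ with the pair $x,\,x+e$. Concatenating these words defines $W$, without reference to the group. Any one coordinate is found by generating one index and performing at most $T$ replacements. ∎

## C Proofs for Sec. 5

### C.1 Proof of Thm. 5

We use two published results.

- Fix constants $0<\beta<\alpha^2<1$. Given two circuits that sample distributions, deciding whether their total variation distance is at most $\beta$ or at least $\alpha$ is in SZK, whichever case is designated "yes" [25].
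- If $\xi$ is a symmetric distribution supported on $S\cup\{1\}$, then $\xi^t(g)\le2\exp(-|g|^2/(2t))$. This is the Varopoulos–Carne bound [7].

For each problem, we exhibit two distributions whose distance is at most $1/32$ in the first case and at least $1/4$ in the second. We sample each within $1/400$ by a circuit constructible in polynomial time. The first result then applies with $\beta=0.04$ and $\alpha=0.24$.

Thm. 3 provides such circuits for all endpoint distributions, since uniform indices and permutations can be drawn from fair bits with exponentially small error. We also need a circuit for $U$.

Let $\xi=\frac12(1+\mu)$ be the lazy step distribution, which is uniform on a list of $2k$ elements. Put $u=\sqrt{\xi^t}$. For $s\in S$, Lem. 1 gives
$$\frac{\|us-u\|^2}{4k}\le\frac12\sum_{g,g'}\xi(g)\xi(g')\|ug-ug'\|^2=L_\xi(u)\le\frac nt.$$
The function $g\mapsto\|ug-u\|$ is subadditive, and $\mathrm{TV}(p,q)\le\|\sqrt p-\sqrt q\|$. Therefore
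$$\mathrm{TV}(\xi^t,\xi^tg)\le2|g|\sqrt{kn/t},\qquad\mathrm{TV}(\xi^t,U)\le2\max_g|g|\sqrt{kn/t},\tag{9}$$
where the second bound follows by averaging the first over $g$. Since $|g|<2^n$, we can sample $U$ to any constant accuracy by applying Thm. 3 to $\xi$ at a time $O(4^nkn)$.

*Part 1.* Compare $\mu^{4t}$ with $U$. Since $\mu U=U\mu=U$, we have $\mu^{4t}-U=(\mu^t-U)^4$, and the distance to $U$ is nonincreasing in time. If $\tau\le t$, then $\|\mu^t-U\|_1\le1/2$, so $\mathrm{TV}(\mu^{4t},U)\le1/32$. If $\tau>4t$, this distance exceeds $1/4$.

For the remaining parts, set $t=4096\,knD^2$ and $r=4\sqrt{tn}=256\,n\sqrt k\,D$. Let $\mathcal B=\{z:|z|\le r\}$. By the Varopoulos–Carne bound,
$$\xi^t(G\setminus\mathcal B)\le2^{n+1}e^{-8n}<0.01.$$
As $S$ is symmetric, $\mathcal B$ and $\mathcal Bg$ are disjoint whenever $|g|>2r$.

*Part 2.* Compare $\xi^t$ with $\xi^tg$. If $|g|\le D$, their distance is at most $1/32$ by Eq. (9). If $|g|>2r$, they put mass at least $0.99$ on the disjoint sets $\mathcal B$ and $\mathcal Bg$, so their distance is at least $0.98$.

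*Part 3.* Compare $\xi^t$ with $U$. If the diameter is at most $D$, their distance is at most $1/32$ by Eq. (9). If it exceeds $2r$, then $\mathcal B$ has a disjoint translate. Hence $U(\mathcal B)\le1/2$, and the distance is at least $0.49$. ∎
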